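\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{MainCor}[Main]{Corollary}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\law}{\operatorname{law}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Chaining, coordinate projections and log-concave processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the random coordinate projections of an arbitrary set $T\subset\R^n$ generated by an arbitrary log-concave vector. We determine, up to absolute constants, their expected radius in every $1$-symmetric norm. We also show that the quadratic empirical process indexed by $T$ obeys the subgaussian bound, once the Gaussian mean width is replaced by a width defined by the vector itself. In particular, isotropic log-concave ensembles have the restricted isometry property with the optimal number of rows. The main tool is a generic chaining bound for vector-valued processes in which only scalar increments are chained.
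\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a random vector in $\R^n$ and let $X_1,\dots,X_k$ be independent copies of $X$. The operator $\Gamma t=(\ip{X_i}{t})_{i=1}^k$ maps a set $T\subset\R^n$ onto the random coordinate projection $\Gamma T\subset\R^k$ of the class $\{\ip{\cdot}{t}:t\in T\}$. Many questions in Empirical Processes theory and in Asymptotic Geometric Analysis are questions about the shape of $\Gamma T$.

When $X$ is subgaussian, this shape is well understood. Mendelson \cite{M11} showed that $\Gamma T$ splits into a small peaky part and a well spread part, and that its further coordinate projections shrink. This was the key to his bounds on the discrepancy of $\Gamma T$. It is also known that $\Gamma/\sqrt k$ almost preserves the Euclidean norm on $T$ \cite{KM,MPT}. In each case the error is governed by the Gaussian mean width of $T$, and the proof combines chaining with the Majorizing Measures theorem.

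For convex geometry the natural assumption is that $X$ is log-concave, for example uniform on a convex body. Sharp results were obtained for special sets or for special measures. The Euclidean sphere was settled in \cite{ALPT}, and sparse vectors were treated in \cite{ALLPT2} up to an iterated logarithm. For unconditional $X$ and general $T$ there are bounds in terms of the exponential mean width of $T$ \cite{MP,ALLPT1}, but comparison with the exponential measure fails for general log-concave vectors \cite{ALLPT1}. The bounds of \cite{M16} hold in great generality, but are expressed by a chaining functional rather than by an expectation.

Here both $T$ and the log-concave vector $X$ are arbitrary. Put
\[
\|x\|_T=\sup_{t\in T}|\ip{t}{x}|,\qquad X_a=\sum_{i=1}^ka_iX_i,\qquad \ell_k(T)=\sup_{|a|\le1}\E\|X_a\|_T .
\]
A norm on $\R^k$ is \emph{$1$-symmetric} if it is invariant under permutations and sign changes of the coordinates.

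\begin{Main}\label{A}
Let $X$ be a centered log-concave vector in $\R^n$, let $T\subset\R^n$ be bounded, and let $\|\cdot\|_E$ be a $1$-symmetric norm on $\R^k$ with dual norm $\|\cdot\|_{E^*}$. Then, with absolute constants,
\[
\E\sup_{t\in T}\|\Gamma t\|_E\ \sim\ \sup_{\|a\|_{E^*}\le1}\E\|X_a\|_T+\sup_{t\in T}\E\|\Gamma t\|_E .
\]
\end{Main}

The left side is $\E\sup_{a,t}\ip{a}{\Gamma t}$. Thus the joint supremum is no larger than what is forced by freezing one of the two variables. For Gaussian $X$ this is Chevet's formula, and for matrices with regular i.i.d.\ entries acting between $\ell_p$ spaces it was proved in \cite{LS}.

Our second result deals with the quadratic process.

\begin{Main}\label{B}
Let $X$ be an isotropic log-concave vector in $\R^n$, let $T\subset\R^n$ be bounded and put $d(T)=\sup_{t\in T}|t|$. Then
\[
\E\sup_{t\in T}\Bigl|\frac1k\sum_{i=1}^k\ip{X_i}{t}^2-|t|^2\Bigr|\ \lesssim\ d(T)\frac{\ell_k(T)}{\sqrt k}+\frac{\ell_k(T)^2}{k}.
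\]
\end{Main}

For Gaussian $X$, $\ell_k(T)$ is the Gaussian mean width, so this is exactly the form of the subgaussian estimate. Since $X_a$ is isotropic when $|a|=1$, we have $\ell_k(S^{n-1})\le\sqrt n$, which recovers the rate in \cite{ALPT}. For sparse vectors we obtain the following.

\begin{MainCor}\label{C}
Let $X$ be isotropic and log-concave, let $\Sigma_s$ be the set of unit vectors with at most $s$ nonzero coordinates, and let $0<\delta<1$. If $k\ge C\delta^{-2}s\log^2(en/s)$, then $\E\sup_{t\in\Sigma_s}\bigl|k^{-1}|\Gamma t|^2-1\bigr|\le\delta$. Moreover, for all $m\le k$ and $s\le n$, the largest operator norm of an $m\times s$ submatrix of $\Gamma$ has expectation at most
\[
C\bigl(\sqrt s\log(en/s)+\sqrt m\log(ek/m)\bigr).
\]
\end{MainCor}

This removes the $\log\log$ factors from \cite{ALLPT2}. For fixed $\delta$ the number of rows cannot be reduced: for the exponential measure, $|\Gamma t|\ge|\ip{X_1}{t}|$ and $\E\|X_1\|_{\Sigma_s}\sim\sqrt s\log(en/s)$. We also prove a Chevet inequality for arbitrary pairs of sets (Corollary \ref{chevet}) and the log-concave version of the shrinking estimate of \cite{M11} (Corollary \ref{shrink}). It is the structural part of \cite{M11} that is extended here; we do not pursue applications to discrepancy.

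All these results rest on Theorem \ref{chain}. It concerns a family of random vectors $(Y_s)_{s\in S}$ whose Laplace transforms are dominated by that of one log-concave vector $\xi$, and it states that
\[
\E\sup_{s}\|Y_s\|_T\lesssim\E\|\xi\|_T+\bigl(\text{a chaining sum for the scalar increments }\ip{t}{Y_s-Y_{s'}}\bigr).
\]
The point is that $\E\|\xi\|_T$ is paid once, and not once for every link of the chain.

Two special cases of Theorem \ref{chain} are recent results of others. If $S$ is a single point, it is the version for norms of Zhao's convex comparison theorem, which is stated and proved with an explicit constant in \cite{WD}. If the chain has one level, it is essentially the comparison of weak and strong moments, conjectured by Lata{\l}a and proved by Zhang \cite{Zh} using relative entropy and mutual information. We claim no novelty for these cases, and our argument may well overlap with theirs. Applying them link by link loses a power of $\log k$ in Theorem \ref{A}, which is why the full statement is needed. The use of transport under an information constraint goes back to \cite{BWO,Liu}. Bayesian arguments were used in \cite{Za,LZ} to prove the Majorizing Measures theorem and the Bernoulli theorem.

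Section \ref{pre} collects the standard facts we use. The chaining theorem is proved in Section \ref{sec:chain}. Section \ref{sec:structure} contains the proof of Theorem \ref{A} and the other structural results, and Theorem \ref{B} and Corollary \ref{C} are proved in Section \ref{sec:quad}.

\section{Preliminaries}\label{pre}

The letters $c,C,\kappa$ denote positive absolute constants. We write $a\lesssim b$ for $a\le Cb$, and $a\sim b$ if also $b\lesssim a$. The Euclidean norm is $|\cdot|$, $(x_i^*)$ is the nonincreasing rearrangement of $(|x_i|)$, and $(\eps_i)$ are independent random signs. Throughout,
\[
w_i=\log(ek/i),\qquad 1\le i\le k .
\]
By monotone convergence we may assume, when convenient, that $T$ is finite.

\subsection{Log-concave vectors}
Log-concavity is preserved by products and by linear maps. If $X$ is log-concave and $N$ is a seminorm, Borell's lemma \cite{BGVV} gives
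\begin{equation}\label{borell}
\|N(X)\|_q\lesssim(q/p)\|N(X)\|_p,\qquad q\ge p\ge1 .
\end{equation}
For a real random variable $\zeta$ and $h\ge1$ put
\[
\|\zeta\|_{[h]}=\sup_{q\ge h}\,(h/q)\|\zeta\|_q .
\]
This is a norm, and $\|\zeta\|_{[h']}\le(h'/h)\|\zeta\|_{[h]}$ for $h'\ge h$. For log-concave $\zeta$ it is equivalent to $\|\zeta\|_h$. Since $\|\zeta\|_q\le\|\zeta\|_{[h]}\max\{1,q/h\}$, expanding the exponential gives
\begin{equation}\label{expo}
\E\exp\Bigl(\frac{h|\zeta|}{2e\|\zeta\|_{[h]}}\Bigr)\le e^{h/2e}+1\le e^h .
\end{equation}
Let $\zeta_1,\dots,\zeta_k$ be random variables, not necessarily independent, with $\|\zeta_i\|_{[1]}\le\sigma$. Truncating at the level $C\sigma w_m$ shows that
\begin{equation}\label{top}
\E\sum_{i\le m}(\zeta_i^*)^2\lesssim\sigma^2mw_m^2 .
\end{equation}
We write $Y\preceq\xi$ if $\E e^{\ip vY}\le\E e^{\ip v\xi}$ for every $v\in\R^n$.

\subsection{Relative entropy}
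$\KL$ denotes relative entropy and $I$ denotes mutual information. We use the chain rule, the data processing inequality, Pinsker's inequality and the variational inequality
\begin{equation}\label{DV}
\E_Qf\le\KL(Q\|P)+\log\E_Pe^f .
\end{equation}
If $V$ takes finitely many values and $Q_V$ is the conditional law of $\omega\sim Q$ given $V$, then
\begin{equation}\label{rule}
\E\KL(Q_V\|P)=\KL(Q\|P)+I(V;\omega).
\end{equation}

Let $\mu$ be a centered log-concave measure on $\R^n$ with a density. Put $D(\nu)=\KL(\nu\|\mu)$, and let $\D$ be the set of compactly supported probability measures with $D(\nu)<\infty$. We use McCann's displacement convexity theorem \cite{Mc} in the following form, which follows from the case of two measures by induction.

\begin{Theorem}\label{mccann}
Let $\nu_1,\dots,\nu_N\in\D$ and let $\lambda_u\ge0$ sum to $1$. There is a coupling $(A_u)$ of the $\nu_u$ such that $D(\law(\sum_u\lambda_uA_u))\le\sum_u\lambda_uD(\nu_u)$.
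\end{Theorem}

Let $\Lambda$ be the logarithmic Laplace transform of $\mu$ and $\Lambda^*$ its Legendre transform.

\begin{Lemma}\label{mean}
If $\Lambda^*(z)<\infty$, $0<\lambda<1$ and $\eps>0$, there is $\nu\in\D$ with mean $\lambda z$ and $D(\nu)\le\lambda\Lambda^*(z)+\eps$.
\end{Lemma}
\begin{proof}
The function $\phi(x)=\inf\{D(\nu):\nu\in\D\text{ has mean }x\}$ is convex. Its Legendre transform is $\Lambda$, by \eqref{DV} and by testing with truncated exponential tilts of $\mu$. Hence $\phi=\Lambda^*$ in the interior of $\{\Lambda^*<\infty\}$. That interior contains $0$, and therefore $\lambda z$. Finally, $\Lambda^*(\lambda z)\le\lambda\Lambda^*(z)$ because $\Lambda^*(0)=0$.
\end{proof}

\section{Chaining for vector-valued processes}\label{sec:chain}

\begin{Theorem}\label{chain}
Let $\xi$ be a centered log-concave vector in $\R^n$. Let $(Y_s)_{s\in S}$ be a finite family of random vectors on $(\Omega,P)$ with $Y_s\preceq\xi$ for all $s$. Let $p\ge1$, and let $\pi_i:S\to S$, $i\ge0$, satisfy $|\pi_iS|\le\exp(2^ip)$, with $\pi_i$ the identity for large $i$. For a bounded set $T\subset\R^n$ put
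\[
\gamma=\sup_{s\in S,\,t\in T}\ \sum_{i\ge0}\bigl\|\ip t{Y_{\pi_is}-Y_{\pi_{i-1}s}}\bigr\|_{[2^ip]},
\]
where the norms are taken under $P$ and terms $Y_{\pi_is}$ with $i<0$ are $0$. Then, for every probability measure $Q$ with $\KL(Q\|P)\le p$,
\[
\E_Q\max_{s\in S}\|Y_s\|_T\lesssim\E\|\xi\|_T+\gamma .
\]
\end{Theorem}

The proof reveals the maximizing pair $(s,t)$ gradually, multiplying the amount of information by a constant at each stage. The gain at a stage has two parts. One comes from the new link in the chain of $s$, and is charged to $\gamma$. The other comes from the new information about $t$, and we reproduce it on an auxiliary copy of $\xi$. The same copy serves all the stages.

\subsection{Changing the fluctuations of a measure}
For a finitely supported probability measure $\pi$ on $\R^n$ and $\nu\in\D$, let
\[
\M_h(\pi,\nu)=\sup\{\Cov(t,A):\ t\sim\pi,\ A\sim\nu,\ I(t;A)\le h\},
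\]
where $\Cov(t,A)=\E\ip tA-\ip{\E t}{\E A}$. This is nonnegative and nondecreasing in $h$. For $h$ at least the entropy of $\pi$ it equals the unconstrained supremum $\M(\pi,\nu)$. By mixing couplings, $\M$ is concave in each of its arguments.

\begin{Lemma}\label{key}
Let $\nu,\eta\in\D$ and $\eps>0$. There is $\nu'\in\D$, with the same mean as $\nu$, such that $D(\nu')\le9(D(\nu)+D(\eta))+\eps$ and
\[
\M(\pi,\nu')\le5\M(\pi,\eta)+\eps
\]
for every finitely supported $\pi$ on the Euclidean unit ball.
\end{Lemma}

\begin{proof}
Let $F(\nu,\eta)$ be the infimum of $D(\law((A+B)/2))$ over all couplings of $A\sim\nu$ and $B\sim\eta$, and put
\[
\Psi(\nu,\eta)=\tfrac98D(\nu)+D(\eta)-2F(\nu,\eta).
\]
By Theorem \ref{mccann}, $\Psi(\nu,\eta)\ge D(\nu)/8\ge0$. A \emph{decomposition} is a finite convex combination $(\nu,\eta)=\sum_u\lambda_u(\nu_u,\eta_u)$ of pairs from $\D$. Let $\Psi_0(\nu,\eta)$ be the infimum of $\sum_u\lambda_u\Psi(\nu_u,\eta_u)$ over all decompositions, and let $\delta(\nu,\eta)=\Psi(\nu,\eta)-\Psi_0(\nu,\eta)\ge0$.

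Fix $\pi$, and write $f(h)=\M_h(\pi,\nu)$ and $g(h)=\M_h(\pi,\eta)$. We claim that
\begin{equation}\label{window}
f(h)-f(7h/8)\le g(7h/8)-g(h/2)\qquad\text{whenever }h>8\delta(\nu,\eta).
\end{equation}
Suppose not. Then there are couplings $(t,A)$ and $(t,B)$ with $I(t;A)\le h$, $I(t;B)\le h/2$ and
\[
\Cov(t,A)+\Cov(t,B)>f(7h/8)+g(7h/8).
\]
Let $\nu_t,\eta_t$ be the conditional laws given $t$; they form a decomposition. Couple $\nu_t$ and $\eta_t$ in an arbitrary way for each $t$, and put $Z=(A+B)/2$. Draw $t'$ from the conditional law of $t$ given $Z$, independently of everything else. Then $(t',Z)$ has the law of $(t,Z)$, so
\[
\Cov(t',A)+\Cov(t',B)=\Cov(t,A)+\Cov(t,B).
\]
Both $I(t';A)$ and $I(t';B)$ are at most $I(t;Z)$. It follows that $I(t;Z)>7h/8$. By \eqref{rule},
\[
\E D(\law(Z\mid t))=D(\law Z)+I(t;Z)\ge F(\nu,\eta)+7h/8 .
\]
The couplings were arbitrary, so $\E F(\nu_t,\eta_t)\ge F(\nu,\eta)+7h/8$. Using \eqref{rule} again,
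\[
\E\Psi(\nu_t,\eta_t)\le\Psi(\nu,\eta)+\tfrac98h+\tfrac12h-\tfrac74h=\Psi(\nu,\eta)-h/8 .
\]
Hence $\delta(\nu,\eta)\ge h/8$, a contradiction. This proves \eqref{window}.

Take $h_0>8\delta(\nu,\eta)$ and put $h_i=(8/7)^ih_0$ for $i\in\mathbb Z$. Since $h_i/2\ge h_{i-6}$, \eqref{window} gives $f(h_i)-f(h_{i-1})\le g(h_{i-1})-g(h_{i-6})$ for $i\ge1$. Summing, $\M(\pi,\nu)\le f(h_0)+5\M(\pi,\eta)$. If $\nu$ is supported in a centered ball of radius $R$, Pinsker's inequality gives $f(h_0)\le R\sqrt{2h_0}$. Therefore
\begin{equation}\label{stable}
\M(\pi,\nu)\le5\M(\pi,\eta)+4R\sqrt{\delta(\nu,\eta)} .
\end{equation}

Now let $\beta>0$ and choose a decomposition with $\sum_u\lambda_u\Psi(\nu_u,\eta_u)\le\Psi_0(\nu,\eta)+\beta$. Decomposing the pieces further gives a decomposition of $(\nu,\eta)$, so $\sum_u\lambda_u\delta(\nu_u,\eta_u)\le\beta$. Also,
\[
\sum_u\lambda_uD(\nu_u)\le8\Psi(\nu,\eta)+8\beta\le9D(\nu)+8D(\eta)+8\beta .
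\]
Let $\nu'$ be the law of $\sum_u\lambda_uA_u$ given by Theorem \ref{mccann}. It has the same mean as $\nu$, and $D(\nu')$ obeys the last bound. Any coupling of $t$ with $\sum_u\lambda_uA_u$ extends to a coupling with $(A_u)$. Applying \eqref{stable} to the pieces and using concavity,
\[
\M(\pi,\nu')\le\sum_u\lambda_u\M(\pi,\nu_u)\le5\sum_u\lambda_u\M(\pi,\eta_u)+4R\sqrt\beta\le5\M(\pi,\eta)+4R\sqrt\beta .
\]
The decomposition does not depend on $\pi$, and it remains to take $\beta$ small.
\end{proof}

\subsection{Proof of Theorem \ref{chain}}
Adding a small independent Gaussian vector to $\xi$, we may assume that its law $\mu$ has a density. We may also assume that $T$ is finite, symmetric and contained in the Euclidean unit ball, and that $\gamma>0$. Let $\omega\sim Q$, and let $(s,\tau)=(s(\omega),\tau(\omega))\in S\times T$ satisfy
\[
\ip\tau{Y_s}=\max_{s'\in S}\|Y_{s'}\|_T .
\]
All expectations below are taken on extensions of $(\Omega,Q)$. Put
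\[
K=2^{13},\qquad h_j=K^{j+1}p,\qquad s_j=\pi_{13j}s,\qquad Z_j=Y_{s_j},\qquad Z_{-1}=0 .
\]
The variable $s_j$ takes at most $\exp(h_j/K)$ values.

\medskip\noindent\emph{Step 1: weights.}
Let $\sigma_j$ be the norm $\|\ip\tau{Y_{s_j}-Y_{s_{j-1}}}\|_{[h_j]}$, computed under $P$ with $(s,\tau)$ frozen. It is a function of $(s,\tau)$. The triangle inequality gives $\sum_j\sigma_j\le K^2\gamma$ pointwise. Put $\bar\sigma_j=\E\sigma_j+2^{-j}K^2\gamma$, so that $\sum_j\bar\sigma_j\le3K^2\gamma$.

Let $\rho_j$ be the smallest power of $4$ that is at least $\max\{1,\max_i4^{-|i-j|}\sigma_i/\bar\sigma_i\}$. Since $\sigma_i/\bar\sigma_i\le2^i$ and $\E\sigma_i\le\bar\sigma_i$,
\begin{equation}\label{weights}
\rho_0=1,\qquad\rho_{j+1}/\rho_j\in\{\tfrac14,1,4\},\qquad\E\rho_j\le11,\qquad\sigma_j\le\rho_j\bar\sigma_j .
\end{equation}
For a random variable $V$ with finitely many values, put
\[
\tau_V=\E[\tau\mid V],\qquad c_j(V)=\E\bigl[\rho_j\KL(Q_V\|P)\bigr].
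\]
We say that $V$ \emph{refines} $U$ if $U$ is a function of $V$.

\medskip\noindent\emph{Step 2: the states.}
We shall construct finitely valued variables $U_0,U_1,\dots$, each refining the previous one, such that $U_j$ determines $s_j$ and $\rho_j$. With $U_j$ comes a random measure $\eta_j\in\D$, which is a function of $U_j$. They will satisfy
\begin{equation}\label{inv}
c_j(U_j)\le h_j/100,\qquad\E[\rho_jD(\eta_j)]\le h_j/100,\qquad\E\eta_j=\eta_0 .
\end{equation}
Let $U_0=s_0$, and let $\eta_0$ be $\mu$ conditioned on a ball of measure at least $1/2$. Then $c_0(U_0)\le2p$ and $D(\eta_0)\le\log2$, so \eqref{inv} holds for $j=0$.

Let $b_j$ be the mean of $\eta_j$, put $e_j=\E\ip\tau{b_j}$, and for $h\ge h_j/100$ define
\[
G_j(h)=\sup\{\E\ip{\tau_V}{Z_j}:\ V\text{ refines }U_j,\ c_j(V)\le h\}.
\]
This function is finite and nondecreasing. It is concave, since one may choose between two variables $V$ by tossing an independent coin and recording the outcome.

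\medskip\noindent\emph{Step 3: one stage.}
Fix a small $\eps>0$. Given $U_j$ and $\eta_j$, we construct the next state so that
\begin{equation}\label{gain}
G_j(h_j)-G_j(h_j/2)\le500(e_{j+1}-e_j)+C\eps .
\end{equation}
Write $U=U_j$ and $h=h_j$. Choose $V$ refining $U$ with $c_j(V)\le h$ and $\E\ip{\tau_V}{Z_j}\ge G_j(h)-\eps$, and put $z=\E[Z_j\mid V]$.

Given $V$, the index $s_j$ is fixed. Hence \eqref{DV} and $Y_{s_j}\preceq\xi$ give $\Lambda^*(z)\le\KL(Q_V\|P)$. By Lemmas \ref{mean} and \ref{key}, for each value of $V$ there is $\nu_V\in\D$ with mean $z/100$ such that
\[
D(\nu_V)\le9\bigl(\Lambda^*(z)/100+D(\eta_j)\bigr)+10\eps,\qquad\M(\cdot,\nu_V)\le5\M(\cdot,\eta_j)+\eps .
\]
By \eqref{weights} and \eqref{inv}, $\E[\rho_jD(\nu_V)]\le0.18h+110\eps\le h/4$.

Given $V$, draw $A\sim\nu_V$ independently of everything else. Let $\iota(u)$ be the mutual information of $V$ and $A$ conditionally on $U=u$. By \eqref{rule}, $\iota(U)\le\E[D(\nu_V)\mid U]$, and so
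\begin{equation}\label{iota}
\E[\rho_j\,\iota(U)]\le h/4 .
\end{equation}
By martingale convergence there is a finitely valued function $\hat A$ of $A$ such that $V'=(U,\hat A)$ satisfies $\E\ip\tau A\le\E\ip{\tau_{V'}}A+\eps$. By \eqref{rule}, data processing and \eqref{iota}, we have $c_j(V')\le h/100+h/4\le h/2$. Since $\E[Z_j\mid V,A]=z$, it follows that
\[
\E\ip{\tau_{V'}}z=\E\ip{\tau_{V'}}{Z_j}\le G_j(h/2).
\]
Also $\E\ip{\tau_V}{Z_j}=\E\ip{\tau_V}z=100\,\E\ip\tau A$. Therefore
\begin{equation}\label{first}
G_j(h)\le G_j(h/2)+100\,\E\ip{\tau_{V'}}{A-z/100}+101\eps .
\end{equation}
Conditioning on $V$, and then using the concavity of $\M$ in its first argument,
\begin{equation}\label{second}
\begin{split}
\E\ip{\tau_{V'}}{A-z/100}&\le\E\M(\law(\tau_{V'}\mid V),\nu_V)\\
&\le5\,\E\M(\law(\tau_{V'}\mid U),\eta_j)+\eps .
\end{split}
\end{equation}

Given $(U,\tau_{V'})$, draw $B$ independently of everything else, in such a way that $\law(B\mid U)=\eta_j$ and
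\begin{equation}\label{third}
\E\ip{\tau_{V'}}{B-b_j}\ge\E\M(\law(\tau_{V'}\mid U),\eta_j)-\eps .
\end{equation}
Define
\[
U_{j+1}=(V,s_{j+1},\rho_{j+1}),\qquad\eta_{j+1}=\law(B\mid V).
\]
The vector $B$ is conditionally independent of $\omega$ given $V'$, and also given $V$. Hence
\[
\E\ip{\tau_{V'}}{B-b_j}=\E\ip\tau{B-b_j}=e_{j+1}-e_j .
\]
Together with \eqref{first}, \eqref{second} and \eqref{third}, this proves \eqref{gain}.

Let us check \eqref{inv}. Clearly $\E\eta_{j+1}=\E\eta_j$. Since $B$ was generated from $(U,A)$, \eqref{rule} and \eqref{iota} give $\E[\rho_jD(\eta_{j+1})]\le h/100+h/4$. Given $V$, the pair $(s_{j+1},\rho_{j+1})$ takes at most $3e^{h}$ values, so
\[
c_j(U_{j+1})\le h+11(h+\log3)\le13h .
\]
Replacing $\rho_j$ by $\rho_{j+1}$ costs at most a factor of $4$, and $52\le K/100$. Thus \eqref{inv} holds at stage $j+1$.

\medskip\noindent\emph{Step 4: summation.}
Let $V$ refine $U_j$, with $c_j(V)\le h_j/2$. Given $V$, the indices $s_j,s_{j-1}$ and the weight $\rho_j$ are fixed, and $\tau_V$ is an average of values of $\tau$ for which $\sigma_j\le\rho_j\bar\sigma_j$. Hence $\|\ip{\tau_V}{Y_{s_j}-Y_{s_{j-1}}}\|_{[h_j]}\le\rho_j\bar\sigma_j$. By \eqref{expo} and \eqref{DV},
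\[
\E\ip{\tau_V}{Z_j-Z_{j-1}}\le2e\bar\sigma_j\,\E\bigl[\rho_j\bigl(1+\KL(Q_V\|P)/h_j\bigr)\bigr]\le24e\bar\sigma_j .
\]
In particular $G_0(h_0/2)\le24e\bar\sigma_0$. If $V$ refines $U_{j+1}$ and $c_{j+1}(V)\le h_{j+1}/2$, then $c_j(V)\le2Kh_j$. Using the concavity of $G_j$,
\begin{align*}
G_{j+1}(h_{j+1}/2)&\le G_j(2Kh_j)+24e\bar\sigma_{j+1}\\
&\le G_j(h_j/2)+4K\bigl(G_j(h_j)-G_j(h_j/2)\bigr)+24e\bar\sigma_{j+1}.
\end{align*}

Fix $J$, independent of $\eps$, such that $\pi_{13J}$ is the identity and $11\log|T|\le h_J/4$. Then $V=(U_J,\tau)$ satisfies $c_J(V)\le h_J/2$, so $\E\ip\tau{Y_s}\le G_J(h_J/2)$. Summing over $j<J$ and applying \eqref{gain},
\[
\E\ip\tau{Y_s}\le2000K(e_J-e_0)+72eK^2\gamma+CJ\eps .
\]
Finally, $\E\eta_J=\eta_0\le2\mu$, so
\[
e_J-e_0\le\E\|b_J\|_T+\|b_0\|_T\le4\E\|\xi\|_T .
\]
Letting $\eps\to0$ completes the proof. \qed

\medskip
The freedom to change the measure allows one to combine several families.

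\begin{Lemma}\label{union}
Let $F_1,\dots,F_N\ge0$, with $N\le e^p$. If $\E_QF_i\le b$ for all $i$ and all $Q$ with $\KL(Q\|P)\le p$, then $\E_P\max_iF_i\le2b$.
\end{Lemma}
\begin{proof}
Partition $\Omega$ into sets $\Omega_i$ on which $F_i$ is maximal, and let $P_i$ be $P$ conditioned on $\Omega_i$. Put $q_i=\KL(P_i\|P)=-\log P(\Omega_i)$ and $\lambda_i=p/(p+q_i)$. By convexity, the assumption applies to $Q=\lambda_iP_i+(1-\lambda_i)P$. Thus $\E_{P_i}F_i\le b(1+q_i/p)$. Now average over $i$, and note that $\sum_iP(\Omega_i)q_i\le\log N\le p$.
\end{proof}

\section{The structure of log-concave coordinate projections}\label{sec:structure}

Every quantity that we bound from above in this section is the expectation of a seminorm of $(X_1,\dots,X_k)$. Replace $X$ by $X-X'$, where $X'$ is an independent copy. By Jensen's inequality this does not decrease such a quantity, and it changes the upper bounds by at most a constant factor. \emph{We therefore assume in the proofs of this section that $X$ is symmetric.} Then $a^*\le b^*$ coordinatewise implies $X_a\preceq X_b$.

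\subsection{Symmetric norms}
Let $L=\lfloor\log_2k\rfloor$ and $J_l=\{i\le k:2^l\le i<2^{l+1}\}$ for $0\le l\le L$. Let $\mathcal P$ be the set of nonincreasing vectors in $\R^k$ that are constant on each $J_l$ and take values in $\{1,2^{-1},\dots,2^{-L-1}\}$. Then $|\mathcal P|=\binom{2L+2}{L+1}\le4k^2$.

\begin{Lemma}\label{round}
Let $\|\cdot\|$ be a $1$-symmetric norm on $\R^k$ with $\|e_1\|=1$. If $\|a\|\le1$, there is $\alpha\in\mathcal P$ with $a^*\le\alpha$ and $\|\alpha\|\le5$.
\end{Lemma}
\begin{proof}
On $J_l$, let $\alpha$ be the smallest allowed value that is at least $a^*_{2^l}$. Then $\alpha_i\le2a^*_{\lceil i/2\rceil}+1/k$, and so $\|\alpha\|\le4\|a\|+1$.
\end{proof}

\begin{Lemma}\label{quant}
Let $\zeta_1,\dots,\zeta_k$ be independent copies of a log-concave variable $\zeta$. For every $1$-symmetric norm,
\[
\bigl\|(\|\zeta\|_{w_i})_{i\le k}\bigr\|_E\lesssim\E\|(\zeta_i)_{i\le k}\|_E .
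\]
\end{Lemma}
\begin{proof}
By \eqref{borell} and the Paley--Zygmund inequality, $\Pr(|\zeta|\ge\|\zeta\|_q/2)\ge e^{-\kappa q}$ for $q\ge1$. If $i\le e^{-\kappa}k$, take $q=\kappa^{-1}\log(k/i)$. A binomial variable with mean at least $i$ is at least $i$ with probability at least $1/2$. Hence $\E\zeta_i^*\ge\|\zeta\|_q/4\gtrsim\|\zeta\|_{w_i}$. For the remaining $i$ we have $\|\zeta\|_{w_i}\lesssim\E|\zeta_i|$. By Jensen's inequality, both $(\E\zeta_i^*)_i$ and $(\E|\zeta_i|)_i$ have norm at most $\E\|(\zeta_i)\|_E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Each of the two terms on the right is at most the left side. For the upper bound, normalize $\|e_1\|_E=\|e_1\|_{E^*}=1$. By Lemma \ref{round},
\[
\sup_{t\in T}\|\Gamma t\|_E\le\max_\alpha F_\alpha,\qquad F_\alpha=\sup_{t\in T}\sum_{i=1}^k\alpha_i(\Gamma t)_i^*,
\]
where $\alpha$ ranges over the elements of $\mathcal P$ with $\|\alpha\|_{E^*}\le5$. Fix such an $\alpha$.

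Let $S$ consist of all sequences $(I_0,\dots,I_l)$, $l\le L$, of disjoint subsets of $\{1,\dots,k\}$ with $|I_r|=|J_r|$, together with a sign $\theta_i$ for each of their elements. For $s\in S$ put
\[
Y_s=\sum_{r\le l}\alpha_{2^r}\sum_{i\in I_r}\theta_iX_i .
\]
Then $F_\alpha\le\max_s\|Y_s\|_T$ and $Y_s\preceq X_\alpha$.

Put $g_l=2^lw_{2^l}$, and note that $g_{l+1}\ge1.1g_l$. There are at most $(2ek/2^r)^{2^r}\le e^{2g_r}$ choices for the signed block $I_r$. Hence at most $\exp(\kappa g_l)$ elements of $S$ have no block beyond $I_l$, for some $\kappa\ge2$. Let $p=\kappa g_0=\kappa\log(ek)$, and let $\pi_js$ be obtained from $s$ by deleting the blocks $I_l$ with $g_l>2^jg_0$. Then $|\pi_jS|\le\exp(2^jp)$. Each block $I_l$ enters the chain exactly once, at an index $j$ with $g_l\le2^jp\le2\kappa g_l$.

Fix $t\in T$, and put $\zeta=\ip Xt$, $w=w_{2^l}$ and $\lambda=w/(2e\|\zeta\|_{[w]})$. By \eqref{expo}, the variable $Z=\sum_{i\in I_l}|\ip{X_i}t|$ satisfies $\E e^{\lambda Z}\le e^{g_l}$. Therefore $\|\lambda Z\|_q\lesssim g_l+q$ for all $q\ge1$, and
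\[
\|Z\|_{[g_l]}\lesssim g_l/\lambda\lesssim2^l\|\zeta\|_{w_{2^l}} .
\]
The chaining sum of the pair $(s,t)$ is thus at most a constant times
\[
\sum_{l\le L}2^l\alpha_{2^l}\|\zeta\|_{w_{2^l}}\le2\sum_{i\le k}\alpha_i\|\zeta\|_{w_i}\le10\bigl\|(\|\zeta\|_{w_i})_i\bigr\|_E\lesssim\E\|\Gamma t\|_E ,
\]
by monotonicity, duality and Lemma \ref{quant}.

Theorem \ref{chain} now shows that whenever $\KL(Q\|P)\le p$,
\[
\E_QF_\alpha\lesssim\E\|X_\alpha\|_T+\sup_{t\in T}\E\|\Gamma t\|_E .
\]
Since $|\mathcal P|\le e^p$ and $\|\alpha\|_{E^*}\le5$, Lemma \ref{union} completes the proof.
\end{proof}

The next corollary describes the peaky part of $\Gamma T$. For $m\le k$ put
\[
M_m(T)=\sup_{t\in T}\Bigl(\sum_{i\le m}((\Gamma t)_i^*)^2\Bigr)^{1/2}.
\]

\begin{Corollary}\label{peak}
If $X$ is isotropic and log-concave, then
\[
\|M_m(T)\|_2\lesssim\ell_k(T)+d(T)\sqrt m\,w_m .
\]
\end{Corollary}
\begin{proof}
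Apply Theorem \ref{A} to the norm $(\sum_{i\le m}(x_i^*)^2)^{1/2}$, whose dual ball lies in the Euclidean ball. Bound the second term by \eqref{top}, and pass from $L_1$ to $L_2$ by \eqref{borell}.
\end{proof}

\subsection{Arbitrary pairs of sets}
Without symmetry in $\R^k$ we still have an upper bound. Let $\mathcal E$ be a vector in $\R^k$ with independent symmetric exponential coordinates.

\begin{Corollary}\label{chevet}
Let $X$ be isotropic and log-concave, let $S\subset\R^k$ and $T\subset\R^n$ be bounded, and put $p=2\log(ek)$. Then
\[
\E\sup_{s\in S}\|X_s\|_T\lesssim\sup_{s\in S}\E\|X_s\|_T+d(T)\Bigl(\E\|\mathcal E\|_S+\sup_{s\in S}\bigl(\sqrt p\,|s|+p\|s\|_\infty\bigr)\Bigr).
\]
\end{Corollary}
\begin{proof}
Assume that $S$ is finite and $d(T)>0$. Apply Lemma \ref{round} to the norm $a\mapsto\E\|X_a\|_T/\E\|X\|_T$, after scaling. This splits $S$ into at most $4k^2$ parts. On each part $X_s\preceq\xi$, for a log-concave $\xi$ with $\E\|\xi\|_T\le5\sup_{s\in S}\E\|X_s\|_T$.

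By Talagrand's theorem on the exponential measure \cite{Ta}, each part has nested partitions $\mathcal A_i$ with $|\mathcal A_i|\le2^{2^i}$ such that
\[
\sup_s\sum_i\bigl(2^{i/2}\operatorname{diam}_2A_i(s)+2^i\operatorname{diam}_\infty A_i(s)\bigr)\lesssim\E\|\mathcal E\|_S ,
\]
where $A_i(s)$ is the cell that contains $s$. Let $\pi_js$ be a fixed representative of $A_{j+\lfloor\log_2p\rfloor}(s)$. Bernstein's inequality gives $\|\ip t{X_a}\|_{[h]}\lesssim|t|(\sqrt h\,|a|+h\|a\|_\infty)$. The claim follows from Theorem \ref{chain} and Lemma \ref{union}.
\end{proof}

\subsection{Shrinking}
Put
\[
R_m(T)=\max_{|I|\le m}\E_\eps\Bigl\|\sum_{i\in I}\eps_iX_i\Bigr\|_T ,
\]
the largest Bernoulli width of an $m$-dimensional coordinate projection of $\Gamma T$. The following bound uses only the one-point case of Theorem \ref{chain}.

\begin{Corollary}\label{shrink}
If $X$ is centered and log-concave, then
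\[
\|R_m(T)\|_2\lesssim w_m\,\E\|X_1+\dots+X_m\|_T\le w_m\sqrt m\,\ell_k(T).
\]
\end{Corollary}
\begin{proof}
Let $I$, a function of the sample, attain the maximum. Put $Y=\sum_{i\in I}\eps_iX_i$ and $w=w_m$. We claim that $Y\preceq\xi=Cw(X_1+\dots+X_m)$. Fix $v$, and put $\zeta=\ip Xv$, $\zeta_i=\ip{X_i}v$ and $\sigma=\|\zeta\|_2$. It suffices to show that
\begin{equation}\label{cosh}
\E\prod_{i\le m}\cosh\zeta_i^*\le\bigl(\E\cosh(Cw\zeta)\bigr)^m .
\end{equation}
By Jensen's inequality, $\E\cosh(\lambda\zeta)\ge\cosh(\lambda\sigma)$ for every $\lambda$. Let $c_0\le1$ be a small absolute constant.

Suppose that $\sigma\ge c_0$. Summing over all subsets of size $m$ bounds the left side of \eqref{cosh} by $(e^w\E\cosh\zeta)^m$. On the other hand, for large $C$,
\[
\E\cosh(Cw\zeta)\ge\bigl(\E\cosh(Cw\zeta/2)\bigr)^2\ge\cosh(Cwc_0/2)\,\E\cosh\zeta\ge e^w\E\cosh\zeta .
\]

Suppose that $\sigma<c_0$. Choose $\theta=C_1w\sigma$ so that $\Pr(|\zeta|>\theta)\le e^{-2w}$. By H\"older's inequality and \eqref{expo},
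\[
\E(\cosh\zeta-1)1_{\{|\zeta|>\theta\}}\le\E\zeta^2e^{|\zeta|}1_{\{|\zeta|>\theta\}}\le C_2\sigma^2e^{-w}.
\]
Since
\[
\prod_{i\le m}\cosh\zeta_i^*\le(\cosh\theta)^m\prod_{i\le k}\bigl(1+(\cosh\zeta_i-1)1_{\{|\zeta_i|>\theta\}}\bigr)
\]
and $ke^{-w}\le m$, the left side of \eqref{cosh} is at most $(e^{C_2\sigma^2}\cosh\theta)^m\le\cosh(Cw\sigma)^m$. This proves \eqref{cosh}.

The relation $Y\preceq\xi$ gives $\E e^{|\ip tY|}\le2\E e^{|\ip t\xi|}$ for all $t$. By \eqref{expo} and \eqref{borell}, it follows that $\|\ip tY\|_{[1]}\lesssim\E|\ip t\xi|$. Theorem \ref{chain}, with $S$ a single point and $p=1$, now yields $\E R_m(T)=\E\|Y\|_T\lesssim\E\|\xi\|_T$. Finally, use \eqref{borell}.
\end{proof}

The factor $w_m$ is necessary, as one sees by taking $n=1$ and $X$ exponential.

\section{Proof of Theorem \ref{B}}\label{sec:quad}

In this section $X$ is isotropic and log-concave, and $T$ is finite. Write $\ell=\ell_k(T)$ and $d=d(T)$. By \eqref{borell}, $\ell\gtrsim d$.

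We use three facts about Bernoulli processes \cite[Chapter 4]{LT}, \cite{Ta}. The first is the contraction principle. The second is Talagrand's minoration: if $N$ vectors $v$ satisfy $\|v\|_\infty\le b$ and are $a$-separated in the Euclidean norm, then
\[
\E\max_v\sum_i\eps_iv_i\gtrsim\min\{a\sqrt{\log N},\,a^2/b\}.
\]
The third is concentration: for any vectors $y_i$ and any bounded set $H$, the upper tail of $\|\sum_i\eps_iy_i\|_H$ beyond its mean is subgaussian, with parameter $C\sup_{u\in H}(\sum_i\ip u{y_i}^2)^{1/2}$.

\begin{Lemma}\label{sud}
There is an absolute constant $\kappa_1\ge1$ such that if $\kappa_1\ell/\sqrt k\le r\le d$, then every $r$-separated subset of $T$ has at most $\exp(C\ell^2/r^2)$ elements.
\end{Lemma}
\begin{proof}
Let $T'\subset T$ be $r$-separated, with $2\le N=|T'|\le e^{c_1k}$. Define
\[
\phi(t)=\frac r4\bigl(\cos(4\ip{X_i}t/r),\ \sin(4\ip{X_i}t/r)\bigr)_{i\le k}\in\R^{2k}.
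\]
For distinct $t,t'\in T'$, the variable $\zeta=\ip X{t-t'}/r$ is log-concave with variance at least $1$. Its density is therefore unimodal and bounded by $1$ \cite{BGVV}, and integration by parts gives $\E\cos4\zeta\le1/2$. By Hoeffding's inequality,
\[
|\phi(t)-\phi(t')|^2=\frac{r^2}8\sum_{i\le k}\bigl(1-\cos(4\ip{X_i}{t-t'}/r)\bigr)\ge\frac{r^2k}{32}
\]
with probability at least $1-e^{-ck}$. If $c_1=\min\{c/3,1\}$, this holds for all pairs with probability at least $1/2$. Talagrand's minoration and the contraction principle give
\[
r\sqrt{k\log N}\lesssim\E\Bigl\|\sum_{i\le k}\eps_iX_i\Bigr\|_T\le\sqrt k\,\ell .
\]
Thus $\log N\le C\ell^2/r^2\le Ck/\kappa_1^2$.

Since $\ell\gtrsim d\ge r$, the assumption on $r$ forces $k\gtrsim\kappa_1^2$. For large $\kappa_1$, the last bound therefore excludes $N=\lfloor e^{c_1k}\rfloor$. Hence no larger separated set exists.
\end{proof}

The next lemma controls one link of the chain.

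\begin{Lemma}\label{link}
Let $\ell/\sqrt k\le r\le d$ and $H=4\operatorname{absconv}(T)\cap2rB_2^n$. If $S\subset H$ and $\log|S|\lesssim\ell^2/r^2$, then
\[
\E\max_{s\in S}\sup_{u\in H}\Bigl|\sum_{i\le k}\eps_i\ip{X_i}s\ip{X_i}u\Bigr|\lesssim r\sqrt k\,\ell .
\]
\end{Lemma}
\begin{proof}
Let $p=\lceil\ell^2/r^2\rceil$, so that $p\le k$ and $p\sim\ell^2/r^2$. Write $M_m=M_m(H)$ and $R_m=R_m(H)$. Since $\ell_k(H)\le4\ell$, Corollaries \ref{peak} and \ref{shrink} give
\begin{equation}\label{MR}
\|M_m\|_2\lesssim\ell+r\sqrt m\,w_m,\qquad\|R_m\|_2\lesssim\sqrt m\,w_m\ell .
\end{equation}
All sums over $m$ below run over $m=p,2p,4p,\dots$ with $m\le k$.

Condition on the sample, fix $s\in S$ and put $a=\Gamma s$. Order the indices by decreasing $|a_i|$. Let $I$ consist of the first $p$ indices, and let $I_m$ consist of those whose rank is in $(m,2m]$. By the Cauchy--Schwarz inequality, the indices in $I$ contribute at most $M_p^2$, for every $u\in H$ and all signs. On $I_m$ we have $|a_i|\le M_m/\sqrt m$.

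Let $Z_s=\|\sum_{i\notin I}\eps_ia_iX_i\|_H$. By the contraction principle,
\[
\E_\eps Z_s\le\sum_m\frac{M_mR_m}{\sqrt m}.
\]
Moreover,
\[
\sup_{u\in H}\Bigl(\sum_{i\notin I}a_i^2\ip{X_i}u^2\Bigr)^{1/2}\le\sum_m\frac{M_m^2}{\sqrt m}.
\]
Neither bound depends on $s$. By concentration and the union bound over $S$,
\[
M_p^2+\E_\eps\max_{s\in S}Z_s\lesssim\sum_m\frac{M_mR_m}{\sqrt m}+\sqrt p\sum_m\frac{M_m^2}{\sqrt m}.
\]
Now integrate over the sample, using \eqref{MR}. Since $\sum_mw_m\lesssim w_p^2$ and $\sum_m\sqrt m\,w_m^2\lesssim\sqrt k$, the result is at most a constant times
\[
\ell^2w_p^2+r\sqrt k\,\ell+\ell^2+r^2\sqrt{pk}.
\]
Finally, $1\le w_p^2\lesssim\sqrt{k/p}\le r\sqrt k/\ell$ and $r\sqrt p\lesssim\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By symmetrization, it suffices to show that
\[
\E\sup_{t\in T}\Bigl|\sum_{i\le k}\eps_i\ip{X_i}t^2\Bigr|\lesssim d\sqrt k\,\ell+\ell^2 .
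\]
If $d\le\kappa_1\ell/\sqrt k$, the left side is at most $\E M_k(T)^2\lesssim\ell^2$, by Corollary \ref{peak}.

Otherwise, put $r_j=2^{-j}d$ and let $J$ be the largest integer with $r_J\ge\kappa_1\ell/\sqrt k$. Let $N_0=\{0\}$, and for $1\le j\le J$ let $N_j$ be a maximal $r_j$-separated subset of $T$. By Lemma \ref{sud}, $\log|N_j|\lesssim\ell^2/r_j^2$.

For $t\in T$, let $t_j$ be a nearest point to $t$ in $N_j$, and put $\Delta_j=t-t_j$. Then $\Delta_0=t$, $|\Delta_j|\le r_j$, and
\[
\ip xt^2=\sum_{j<J}\ip x{t_{j+1}-t_j}\ip x{\Delta_j+\Delta_{j+1}}+\ip x{\Delta_J}^2 .
\]
Both $t_{j+1}-t_j$ and $\Delta_j+\Delta_{j+1}$ belong to $H_j=4\operatorname{absconv}(T)\cap2r_jB_2^n$, and the former takes at most $|N_j||N_{j+1}|$ values. By Lemma \ref{link}, the $j$th term contributes at most $Cr_j\sqrt k\,\ell$. These bounds sum to $Cd\sqrt k\,\ell$. By Corollary \ref{peak}, the last term contributes at most
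\[
\E M_k(H_J)^2\lesssim\ell^2+kr_J^2\lesssim\ell^2 . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
If $|a|=1$, then $X_a$ is isotropic and log-concave. Applying \eqref{top} to its $n$ coordinates gives $\ell_k(\Sigma_s)\lesssim\sqrt s\log(en/s)$. The first claim follows from Theorem \ref{B}. The largest norm of an $m\times s$ submatrix of $\Gamma$ equals $M_m(\Sigma_s)$, so the second claim follows from Corollary \ref{peak}.
\end{proof}

\end{document}
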